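\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\ep}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{Counting quintic fields with square discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11R45 (11R21, 11N35, 11H06)}

\begin{abstract}
Malle's conjecture predicts the number of quintic fields with Galois group $A_5$ and discriminant at most $X$. We show that there are $O_\ep(X^{23/24+\ep})$ such fields. This falls short of the conjectured exponent $1/2$, but improves on $39/40$, the best exponent previously announced. The same bound holds, uniformly, for the quintic fields with any given quadratic resolvent. The proof places each field in a pencil of hyperplane sections of a quintic curve of small height, and applies the geometric sieve along the pencil.
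\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree five, with discriminant $D_K$. By the Galois group of $K$ we mean that of its normal closure, viewed as a transitive subgroup of $S_5$. This group lies in $A_5$ exactly when the equation
\begin{equation}\label{square}
y^2=D_K
\end{equation}
has an integer solution. Our purpose is to bound how often this happens. We count fields up to isomorphism, and write $N(G;X)$ for the number of quintic fields with Galois group $G$ and $|D_K|\le X$.

A conjecture of Malle \cite{Mal04} asserts that
\begin{equation}\label{malle}
N(A_5;X)\sim cX^{1/2}\log X
\end{equation}
for some $c>0$. Since $A_5$ is the smallest non-solvable group, this is the first case of the conjecture in which the fields cannot be built from abelian extensions.

The known upper bounds are far from (\ref{malle}). Bhargava \cite{Bha10} proved that the number of all quintic fields with $|D_K|\le X$ is asymptotic to a constant multiple of $X$, and that $N(A_5;X)=o(X)$. Shankar and Tsimerman \cite{ST14} used the Selberg sieve to obtain
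\[N(A_5;X)\ll_\ep X^{199/200+\ep}.\]
The strongest estimate of which we are aware is
\begin{equation}\label{bct}
N(A_5;X)\ll_\ep X^{39/40+\ep},
\end{equation}
announced by Bhargava, Cojocaru and Thorne \cite{BCT}, whose manuscript we have not seen.

A second approach is available for $A_5$-fields that are not totally real. By the work of Khare and Wintenberger \cite{KW09} these give rise to modular forms of weight one, which are counted by Duke \cite{Duk95} and by Michel and Venkatesh \cite{MV02}. This is effective when the level of the form is close to $D_K^{1/2}$, but it says nothing about totally real fields.

Our argument uses (\ref{square}) only through the consequence that $D_K$ is square-full. We therefore prove the following more general result.

\begin{thm}\label{main}
Let $X\ge 2$ and let $m\le X$ be a positive integer. The number of quintic fields $K$ with $|D_K|\le X$, such that every prime dividing $D_K$ exactly once is a factor of $m$, is
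\[\ll_\ep X^{23/24+\ep}\]
for any $\ep>0$. The implied constant does not depend on $m$.
\end{thm}

If a prime divides $D_K$ exactly once, then its inertia group is generated by a transposition, and the Galois group is $S_5$. The case $m=1$ thus yields our principal application.

\begin{thm}\label{a5}
We have
\[N(A_5;X)\ll_\ep X^{23/24+\ep}.\]
Indeed all but $O_\ep(X^{23/24+\ep})$ of the quintic fields with $|D_K|\le X$ have Galois group $S_5$.
\end{thm}

Taking instead $m=|d|$, where $d$ is a square-free integer, we obtain the corresponding statement for the equation $dy^2=D_K$.

\begin{thm}\label{twist}
For every quadratic field $k$ there are $O_\ep(X^{23/24+\ep})$ quintic fields $K$ with $|D_K|\le X$ and $\Q(\sqrt{D_K})=k$. The implied constant does not depend on $k$.
\end{thm}

To explain the exponents, put $B=X^{1/40}$. Bhargava's parametrization \cite{Bha08} attaches to $K$ a quadruple of alternating $5\times5$ integer matrices, whose $40$ entries are typically of size $B$. When $D_K$ is square-full, the quadruple is a singular point of the discriminant hypersurface modulo every ramified prime $p>5$. The geometric sieve of Ekedahl \cite{Eke91}, Poonen \cite{Poo03} and Bhargava \cite{Bha14} exploits this by fixing all the variables but one. It saves a factor $B$, which corresponds to the exponent in (\ref{bct}).

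We apply the sieve along one-parameter families that contain many more than $B$ quintic rings. The four matrices span a lattice $W$ of determinant about $B^4$ in $\Z^{10}$. By Minkowski's theorem, $W$ lies in a lattice $U$ of rank five whose determinant is only $O(B^{10/3})$. Such a lattice defines a Pfaffian quintic curve in $\PP^4$, of the kind studied by Fisher \cite{Fis08}, and $K$ is the field of definition of a point on a hyperplane section. We move the hyperplane in a pencil. About $XB^{-5/3}=X^{23/24}$ pencils are enough to cover all the fields, and each pencil contains $O(X^\ep)$ of those that we wish to count. The use of Minkowski's theorem to cover lattice points by few subspaces is well known; see B\'ar\'any, Harcos, Pach and Tardos \cite{BHPT01}, for example.

Two further ingredients are needed. We have no control over the curve that Minkowski's theorem supplies, so we must show that every curve which can arise carries a suitable pencil. We must also improve on the bound $O(X^{39/40})$ for the cusps in \cite[Lemma 11]{Bha10}.

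These results do not establish the upper bound predicted by (\ref{malle}). To go further along the same lines one would have to show that most of our pencils contain no field with square-full discriminant, and we have not been able to do this.

\section{The geometric sieve on a pencil}\label{sieve}

Throughout the paper, implied constants are absolute, apart from a dependence on $\ep$ and any other dependence that is indicated. The value of $\ep$ may change from line to line.

The form of the sieve that we need concerns a single binary form. The device of confining the relevant primes to the divisors of a resultant also appears in Bhargava's work \cite{Bha25} on van der Waerden's conjecture.

\begin{lemma}\label{binary}
Let $c\ge1$ and $X\ge2$, and let $q\le X^c$ be a positive integer. Let $\phi\in\Z[x,y]$ be a non-zero form of degree $10$, with coefficients of modulus at most $X^c$, having at least two simple zeros in $\PP^1(\C)$. Then there are $O_{c,\ep}(X^\ep)$ pairs of coprime integers $x,y$ with $|x|,|y|\le X^c$ such that
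\begin{enumerate}
\item[(i)] $\phi(x,y)$ is not divisible by the fifteenth power of any prime, and
\item[(ii)] every prime $p\nmid q$ which divides $\phi(x,y)$ also divides both partial derivatives $\phi_x(x,y)$ and $\phi_y(x,y)$.
\end{enumerate}
\end{lemma}

To prove this, write $\phi=fg$ with $f,g\in\Z[x,y]$, where $f$ is the product of the non-constant irreducible factors of $\phi$ which have multiplicity one. Then $f$ is square-free, has degree $n\ge2$, and has no zero in common with $g$. Hence
\[R=\mathrm{Res}(f,g)\,\mathrm{Res}(f_x,f_y)\]
is a non-zero integer, and $|R|\le X^{O_c(1)}$. Here $\mathrm{Res}(f,g)=g^n$ if $g$ is constant.

Let $x,y$ be as in the lemma, and let $p\nmid q$ be a prime factor of $f(x,y)$. By (ii), $p$ divides the values of $gf_x$ and $gf_y$ at $(x,y)$. Thus $(x:y)$ is a common zero modulo $p$ either of $f$ and $g$, or of $f_x$ and $f_y$. In both cases $p\mid R$. It now follows from (i) that $f(x,y)$ divides $(qR)^{14}$. There are therefore $O_{c,\ep}(X^\ep)$ possibilities for the non-zero integer $k=f(x,y)$.

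It remains to count the solutions for a given $k$. Let $E$ be the splitting field of $f$, so that $[E:\Q]\le10!$. There is a non-zero integer $a$ with $|a|\le X^{O_c(1)}$ such that $af=\ell_1\cdots\ell_n$, where the $\ell_i$ are pairwise non-proportional linear forms over $\Ocal_E$, and all conjugates of their coefficients have modulus at most $X^{O_c(1)}$. The ideal generated by $\ell_i(x,y)$ divides $(ak)$. Hence it is one of at most $\tau(|ak|)^{[E:\Q]}$ ideals, where $\tau$ is the divisor function.

Each conjugate of the non-zero algebraic integer $\ell_i(x,y)$ has modulus between $X^{-O_c(1)}$ and $X^{O_c(1)}$. So two such values which generate the same ideal differ by a unit whose logarithmic embedding has length $O_c(\log X)$. There are only finitely many algebraic integers of bounded degree with bounded conjugates. Consequently $E$ contains $O(1)$ roots of unity, and the non-zero vectors of its unit lattice have length $\gg1$. The number of units in question is therefore $O_c((\log X)^{10!})$. Thus each of $\ell_1(x,y)$ and $\ell_2(x,y)$ takes $O_{c,\ep}(X^\ep)$ values. These determine $x$ and $y$, and the lemma follows.
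\bigskip

We next describe the forms to which Lemma \ref{binary} will be applied. Let $\La\cong\Z^{10}$ be the lattice of alternating $5\times5$ integer matrices $M=(a_{ij})$, on which $\gamma\in\SL_5$ acts by $\gamma\cdot M=\gamma M\gamma^{T}$. The five principal $4\times4$ Pfaffians of $M$ cut out the variety $\Gcal\subset\PP^9$ of matrices of rank two. This is the Grassmannian $\mathrm{Gr}(2,5)$, which is smooth and irreducible, of dimension $6$ and degree $5$. For a sublattice $W\subseteq\La$ we write $\PP(W)$ for the linear subspace of $\PP^9$ that it spans.

The group $\GL_4\times\SL_5$ acts on quadruples $\M=(M_1,\ldots,M_4)$, with $\GL_4$ forming linear combinations. We use the following facts, due to Wright and Yukie \cite{WY92} and Bhargava \cite{Bha08}; see also \cite[\S2]{Bha10}.
\begin{enumerate}
\item[(P1)] To each $\M\in\La^4$ is attached a commutative ring $R(\M)$ with a $\Z$-basis of five elements, whose structure constants are fixed integer polynomials in the entries of $\M$. Its isomorphism class depends only on the orbit of $\M$ under $\GL_4(\Z)\times\SL_5(\Z)$. The ring of integers of every quintic field arises in this way.
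\item[(P2)] The discriminant $\Delta(\M)$ of $R(\M)$ is a form of degree $40$, and
\[\Delta((g,\gamma)\M)=\det(g)^{10}\Delta(\M).\]
\item[(P3)] If $\M$ is a complex quadruple with $\Delta(\M)\ne0$, then the $\PP^3$ spanned by $\M$ meets $\Gcal$ in exactly five distinct points, no four of which are coplanar. If moreover $\M\in\La^4$, then $R(\M)$ is an order in the quintic field $K$ if and only if the five points are conjugate over $\Q$ and one of them has field of definition isomorphic to $K$.
\item[(P4)] The real quadruples with $\Delta\ne0$ form three orbits under $\GL_4(\R)\times\SL_5(\R)$, and their stabilizers have order at most $120$.
\end{enumerate}

It suffices to prove Theorem \ref{main} for the fields with $X/2<|D_K|\le X$, provided that we obtain the bound $O((mX)^\ep X^{23/24})$ for every positive integer $m$. There are $O(X^{1/4+\ep})$ cyclic quintic fields in this range, by the Kronecker--Weber theorem, and Kl\"uners \cite{Klu06} has shown that $N(D_5;X)\ll X^{3/4+\ep}$. The remaining transitive subgroups of $S_5$ are doubly transitive. We therefore let $\Fcal$ be the set of quintic fields with $X/2<|D_K|\le X$ and doubly transitive Galois group, such that every prime dividing $D_K$ exactly once divides $m$.

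If $W\subset\La$ is a lattice of rank four with basis $\M$, we may write $R(W)$ and $\Delta(W)$ for $R(\M)$ and $\Delta(\M)$. We call $W$ \emph{admissible} if $R(W)\cong\Ocal_K$ for some $K\in\Fcal$. An admissible lattice is primitive. Indeed, if $W'=\La\cap\Q W$, then $R(W')$ is an order in $K$ by (P3), while $D_K=[W':W]^{10}\Delta(W')$ by (P2). This forces $W'=W$.

By a \emph{pencil} we mean a pair $N\subset U$ of primitive sublattices of $\La$, of ranks three and five. Extend a basis $E_1,E_2,E_3$ of $N$ to a basis $E_1,\ldots,E_5$ of $U$. The primitive lattices of rank four lying between $N$ and $U$ are then
\begin{equation}\label{member}
W=N+\Z(xE_4+yE_5),\qquad \gcd(x,y)=1,
\end{equation}
and $\Delta(W)$ is the value of
\begin{equation}\label{phi}
\phi(x,y)=\Delta(E_1,E_2,E_3,xE_4+yE_5).
\end{equation}
By (P2) this is a form of degree $10$. We call the pencil \emph{good} if $\phi$ is non-zero and has at least six distinct zeros in $\PP^1(\C)$. This does not depend on the choice of basis. For a good pencil at least two of the zeros are simple.

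Suppose that the lattice (\ref{member}) is admissible, so that $\phi(x,y)=D_K$. We claim that conditions (i) and (ii) of Lemma \ref{binary} hold with $q=30m$. Let $e_i$ and $f_i$ be the ramification indices and residue degrees of the primes of $K$ above $p$. The standard bound for the different gives
\[v_p(D_K)\le\sum_i f_i\big(e_i-1+e_iv_p(e_i)\big)\le14,\]
which proves (i). If $p\mid D_K$ and $p\nmid30m$, then the ramification is tame and
\[\sum_if_i(e_i-1)=v_p(D_K)\ge2.\]
The left side is the dimension of the nilradical of $\Ocal_K/p\Ocal_K$, which lies in the kernel of the trace form. Hence all the $4\times4$ minors of the matrix of the trace form vanish modulo $p$. By (P1) the entries of this matrix are integer polynomials in $\M$, and its determinant is $\Delta(\M)$. All the first partial derivatives of $\Delta$ therefore vanish modulo $p$ at $(E_1,E_2,E_3,xE_4+yE_5)$, which proves (ii). This property of maximal orders also underlies the treatment of quintic fields in \cite{Bha14}.

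We shall sort the admissible lattices by means of reduction theory. Set $B=X^{1/40}$. For positive numbers $r_1\le\cdots\le r_n$ we write
\[\del(r)=\prod_{i<j}\frac{r_j}{r_i}.\]
A \emph{shape} $(\la,t)$ consists of integral powers of two $\la_1\le\cdots\le\la_4$ and $t_1\le\cdots\le t_5$ such that
\begin{equation}\label{shape1}
\la_1\la_2\la_3\la_4\asymp B^4,\qquad t_1t_2t_3t_4t_5\asymp1,
\end{equation}
and
\begin{equation}\label{shape2}
\la_kt_it_j\gg1\qquad\text{whenever $i<j$ and $k+i+j=8$.}
\end{equation}
Given a shape, we equip $\La\otimes\R$ with the Euclidean norm
\[\|M\|^2=\sum_{i<j}\Big(\frac{a_{ij}}{t_it_j}\Big)^2,\]
for which $\det\La\asymp1$. We let $\Wcal(\la,t)$ be the set of admissible lattices whose $k$-th successive minimum is $\asymp\la_k$ for $1\le k\le4$. The following lemma will be proved in \S\ref{last}.

\begin{lemma}\label{reduce}
With a suitable choice of the absolute constants in these definitions, we have
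\[\#\Fcal\ll\sum_{(\la,t)}\frac{\#\Wcal(\la,t)}{\del(t)}.\]
In any shape the numbers $\la_k$ and $t_i$ lie between $X^{-O(1)}$ and $X^{O(1)}$, so that the sum has $O((\log X)^9)$ terms.
\end{lemma}

The main work lies in the shapes which are not too skew, and for these we have the following estimate.

\begin{prop}\label{bulk}
If $\del(\la)\del(t)\le B^{5/3}$, then
\[\#\Wcal(\la,t)\ll(mX)^\ep\,\del(t)B^{115/3}.\]
\end{prop}

We prove this in the next section, and deduce Theorem \ref{main} in \S\ref{sum}.

\section{Covering by pencils}\label{cover}

We need two auxiliary results. The first provides a good pencil inside any lattice $U$ containing $W$. Its proof is the subject of \S\ref{geom}.

\begin{prop}\label{good}
Let $W$ be an admissible lattice with basis $M_1,\ldots,M_4$, and let $U\supset W$ be any primitive sublattice of $\La$ of rank five. Then there is an integer $h$ with $0\le h\le650$ such that
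\begin{equation}\label{Ndef}
N=\Z M_1+\Z M_2+\Z(M_4+hM_3)
\end{equation}
and $U$ form a good pencil.
\end{prop}

The second is an upper bound for the number of sublattices of a given lattice, of the type that goes back to Schmidt \cite{Sch68}. We include the short proof in \S\ref{last}.

\begin{lemma}\label{sublat}
Let $\Gamma$ be a Euclidean lattice of rank $n\le10$, with successive minima $\mu_1,\ldots,\mu_n$, and put
\[P_\Gamma(r)=\prod_{i=1}^n\max(1,r/\mu_i).\]
Let $r_1\le\cdots\le r_s$ be positive. The number of sublattices of rank $s$ whose $k$-th minimum is $\asymp r_k$ for each $k$ is
\[\ll\del(r)^{-1}\prod_{k=1}^sP_\Gamma(r_k).\]
\end{lemma}

In particular we have
\[P_\La(r)=\prod_{i<j}\max(1,rt_it_j).\]

It will be convenient to write $\alpha_k=\la_{k+1}/\la_k\ge1$ and $\beta_i=t_{i+1}/t_i\ge1$. Then
\begin{equation}\label{deltas}
\del(\la)=\alpha_1^3\alpha_2^4\alpha_3^3,\qquad
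\del(t)=\beta_1^4\beta_2^6\beta_3^6\beta_4^4,
\end{equation}
and (\ref{shape1}) gives
\begin{equation}\label{roots}
\begin{split}
\la_1\asymp B(\alpha_1^3\alpha_2^2\alpha_3)^{-1/4},\qquad
&\la_2\asymp B(\alpha_1^{-1}\alpha_2^2\alpha_3)^{-1/4},\\
t_1t_2\asymp(\beta_1^3\beta_2^6\beta_3^4\beta_4^2)^{-1/5},\qquad
&t_4t_5\asymp(\beta_1^2\beta_2^4\beta_3^6\beta_4^3)^{1/5}.
\end{split}
\end{equation}
For the rest of this section we assume that $\del(\la)\del(t)\le B^{5/3}$. Since $\la_1\gg B\del(\la)^{-1/4}$ and $\la_2\gg B\del(\la)^{-1/8}$, we have
\begin{equation}\label{lasize}
B^{7/12}\ll\la_1\ll B,\qquad\la_2\gg B^{2/3}.
\end{equation}
Similarly
\begin{equation}\label{tsize}
(t_1t_2)^{-1}+t_4t_5\ll\del(t)^{1/5}\le B^{1/3}.
\end{equation}

We now attach a good pencil to each $W\in\Wcal(\la,t)$. By reduction theory \cite{Cas59}, $W$ has a basis $M_1,\ldots,M_4$ such that
\begin{equation}\label{orth}
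\|x_1M_1+\cdots+x_4M_4\|\asymp\max_k\la_k|x_k|
\end{equation}
for all real $x_k$. In particular $\det W\asymp B^4$. As $W$ is primitive, orthogonal projection identifies $\La/W$ with a lattice of rank six and determinant $\asymp B^{-4}$. By Minkowski's theorem, a shortest non-zero vector of this lattice has length $O(B^{-2/3})$. Lift it to $M_5\in\La$. On subtracting an element of $W$ we may suppose that $\|M_5\|\ll\la_4$. Then $U=W+\Z M_5$ is primitive, and
\[\det U\ll B^{10/3}=Y^5,\qquad\text{where }Y=B^{2/3}.\]
We take $N$ to be the lattice (\ref{Ndef}) given by Proposition \ref{good}. By (\ref{orth}), its successive minima are of orders $\la_1,\la_2,\la_4$.

We claim that any one pencil $N\subset U$ is attached to $O((mX)^\ep)$ lattices. Starting from one such lattice $W$, we use
\[(E_1,\ldots,E_5)=(M_1,\,M_2,\,M_4+hM_3,\,M_3,\,M_5)\]
to define the form (\ref{phi}). The entries of the $E_i$, and hence the coefficients of $\phi$, have modulus at most $X^{O(1)}$. Now let $W'\in\Wcal(\la,t)$ be any lattice of the form (\ref{member}). It contains a matrix outside $N$ of norm $O(\la_4)$. By Cramer's rule the coordinates of this matrix in the basis $E_1,\ldots,E_5$ have modulus at most $X^{O(1)}$, and the last two of them form a non-zero integer multiple of $(x,y)$. Hence $|x|,|y|\le X^{O(1)}$. We checked conditions (i) and (ii) in \S\ref{sieve}, so the claim follows from Lemma \ref{binary}, applied with $q=30m$ and with $mX$ in place of $X$.

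It remains to count the pencils. Let $\nu_1\le\cdots\le\nu_5$ be the successive minima of $U$, rounded up to powers of two. Then
\begin{equation}\label{nusize}
(t_4t_5)^{-1}\le\nu_i\ll\la_4,\qquad\nu_1\cdots\nu_5\ll Y^5.
\end{equation}
There are $O((\log X)^5)$ possibilities for $\nu$. If $T(\nu)$ denotes the number of our pencils with a given $\nu$, it will therefore suffice to prove that
\begin{equation}\label{goal}
T(\nu)\ll\del(t)B^{115/3}.
\end{equation}
We apply Lemma \ref{sublat} first to $U\subset\La$ and then to $N\subset U$, and obtain
\begin{equation}\label{Tnu}
T(\nu)\ll\frac{\la_1^2}{\del(\nu)\la_4^2}\prod_{i=1}^5
P_\La(\nu_i)\max\Big(1,\frac{\la_1}{\nu_i}\Big)\max\Big(1,\frac{\la_2}{\nu_i}\Big)\frac{\la_4}{\nu_i}.
\end{equation}
In the typical case $\la_k\asymp B$, $t_i\asymp1$, $\nu_i\asymp Y$, the right side has order $Y^{35}B^{15}=B^{115/3}$. We must check that nothing is lost in the other cases.

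Put
\[\nu_i^+=\max(1,\nu_i/Y),\qquad\nu_i^-=\max(1,Y/\nu_i),\qquad Q_\pm=\prod_{i=1}^5\nu_i^\pm.\]
Then $\nu_1\cdots\nu_5=Y^5Q_+/Q_-$, so that $Q_+\ll Q_-$ by (\ref{nusize}). Let $\bar\nu\ll Y$ be the geometric mean of the $\nu_i$. Let $I$ be the set of indices with $\nu_i>\bar\nu$, and let $J$ be its complement. Since $\prod_{i\in I}(\nu_i/\bar\nu)=\prod_{j\in J}(\bar\nu/\nu_j)$, we have
\begin{equation}\label{deltanu}
\del(\nu)\ge\prod_{i\in I}\prod_{j\in J}\frac{\nu_i}{\nu_j}
=\Big(\prod_{i\in I}\frac{\nu_i}{\bar\nu}\Big)^5\gg Q_+^5.
\end{equation}

Next we show that
\begin{equation}\label{Pbound}
P_\La(\nu_i)\ll\del(t)^{1/5}\nu_i^{10}(\nu_i^-)^3.
\end{equation}
By (\ref{tsize}) we have $P_\La(r)\ll r^{10}$ for $r\ge Y$, which settles the case $\nu_i\ge Y$. On the interval $(t_4t_5)^{-1}\le r\le Y$, the logarithm of $r^{-7}P_\La(r)$ is a convex function of $\log r$, and so attains its maximum at an endpoint. At $r=Y$ we have $r^{-7}P_\La(r)\ll Y^3$. At the other endpoint, (\ref{tsize}) gives
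\[r^{-7}P_\La(r)=(t_4t_5)^7\ll\del(t)^{1/5}B^2=\del(t)^{1/5}Y^3.\]
Thus $P_\La(r)\ll\del(t)^{1/5}r^7Y^3$ on the whole interval, which completes the proof of (\ref{Pbound}).

Finally, since $\la_2\gg Y$ by (\ref{lasize}), we have
\[\max\Big(1,\frac{\la_2}{\nu_i}\Big)\ll\frac{\la_2}{\nu_i}\nu_i^+,\qquad
\max\Big(1,\frac{\la_1}{\nu_i}\Big)\le\frac{\la_1}{\nu_i}\nu_i^+\max\Big(1,\frac{Y}{\la_1}\Big).\]
Inserting these bounds and (\ref{Pbound}) into (\ref{Tnu}), we find that
\[T(\nu)\ll\del(t)\cdot\frac{(\nu_1\cdots\nu_5)^7Q_-^3Q_+^2}{\del(\nu)}
\cdot\la_1^7\la_2^5\la_4^3\max\Big(1,\frac{Y}{\la_1}\Big)^5.\]
By (\ref{deltanu}) the middle factor is
\[\ll Y^{35}(Q_+/Q_-)^4\ll B^{70/3}.\]
Since $\la_1\la_2^2\le\la_3^3$, we have $\la_1^7\la_2^5\la_4^3\le\la_1^3(\la_1\la_2\la_3\la_4)^3$. By (\ref{shape1}) and (\ref{lasize}), the last factor is therefore
\[\ll B^{12}\max(\la_1^3,\,Y^5\la_1^{-2})\ll B^{15}.\]
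This proves (\ref{goal}), and with it Proposition \ref{bulk}.

\section{Summing over the shapes}\label{sum}

Since $B^{115/3}=X^{23/24}$, Theorem \ref{main} will follow from Lemma \ref{reduce} once we know that
\begin{equation}\label{each}
\frac{\#\Wcal(\la,t)}{\del(t)}\ll(mX)^\ep B^{115/3}
\end{equation}
for every shape. By Proposition \ref{bulk} we may assume that $\del(\la)\del(t)>B^{5/3}$. For these shapes we simply count all lattices, whether admissible or not. (The distribution of quintic rings among shapes has been studied by Vemulapalli \cite{Vem24}.)

Write $w_{kij}=\la_kt_it_j$ for $1\le k\le4$ and $1\le i<j\le5$. The product of these forty numbers is $\asymp X$, by (\ref{shape1}). Lemma \ref{sublat} therefore gives
\begin{equation}\label{trivial}
\frac{\#\Wcal(\la,t)}{\del(t)}\ll\frac{X}{\del(\la)\del(t)}\,\Pi,
\qquad\text{where }\Pi=\prod_{k}\prod_{i<j}\max(1,w_{kij}^{-1}).
\end{equation}
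The numbers $w_{kij}$ are non-decreasing in each index. If $w_{112}\ge1$, then $\Pi=1$, and (\ref{each}) follows at once.

Suppose then that $w_{112}<1$. By (\ref{roots}) we have $w_{112}\asymp B/\chi$, where
\[\chi=(\alpha_1^3\alpha_2^2\alpha_3)^{1/4}(\beta_1^3\beta_2^6\beta_3^4\beta_4^2)^{1/5}.\]
By (\ref{shape2}) and monotonicity, the factors of $\Pi$ with $k+i+j\ge8$ are $O(1)$. There are thirteen other factors. We bound each of the three with $kij=112$, $113$, $212$ by $w_{112}^{-1}\ll\chi/B$. For the remaining ten we use the inequality $\max(1,w^{-1})\ll w'/w$, valid whenever $w'\ge w$ is one of the numbers in (\ref{shape2}). Our choices are as follows.
\[
\begin{array}{c|c|c@{\qquad\qquad}c|c|c}
w&w'&w'/w&w&w'&w'/w\\ \hline
w_{114}&w_{125}&\beta_1\beta_4&w_{214}&w_{314}&\alpha_2\\
w_{115}&w_{125}&\beta_1&w_{223}&w_{224}&\beta_3\\
w_{123}&w_{125}&\beta_3\beta_4&w_{312}&w_{413}&\alpha_3\beta_2\\
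w_{124}&w_{125}\text{ or }w_{224}&\beta_4\text{ or }\alpha_1&w_{313}&w_{413}&\alpha_3\\
w_{213}&w_{314}&\alpha_2\beta_3&w_{412}&w_{413}&\beta_2
\end{array}
\]
For $w_{124}$ we take the geometric mean of the two bounds. Multiplying, and recalling (\ref{deltas}), we obtain
\begin{align*}
\Pi&\ll B^{-3}\chi^3\,\alpha_1^{1/2}\alpha_2^2\alpha_3^2\,\beta_1^2\beta_2^2\beta_3^3\beta_4^{5/2}\\
&=B^{-3}\alpha_1^{11/4}\alpha_2^{7/2}\alpha_3^{11/4}\,
\beta_1^{19/5}\beta_2^{28/5}\beta_3^{27/5}\beta_4^{37/10}\\
&\le B^{-3}\del(\la)\del(t).
\end{align*}
Thus (\ref{trivial}) is $O(B^{37})$ in this case. This establishes (\ref{each}), and hence Theorem \ref{main}.

\section{Proof of Proposition \ref{good}}\label{geom}

Let
\[\Ccal=\Gcal\cap\PP(U),\]
which is an algebraic subset of $\PP(U)\cong\PP^4$ defined over $\Q$. By (P3), the hyperplane $\PP(W)$ meets $\Ccal$ in five points $\xi_1,\ldots,\xi_5$, which span $\PP(W)$. Since $W$ is admissible, the absolute Galois group of $\Q$ permutes them doubly transitively. Our first task is to show that $\Ccal$ is an irreducible curve of degree five.

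Every component of $\Ccal$ has dimension at least $6+4-9=1$. It therefore meets the hyperplane $\PP(W)$, and since it does so in a finite set, it is a curve. As $\Gcal$ has degree five, B\'ezout's theorem shows that $\Gcal$ and $\PP(W)$ meet transversally in $\PP^9$ at each $\xi_i$. Hence $\Ccal$ is smooth at $\xi_i$, and transversal there to $\PP(W)$. It follows that each $\xi_i$ lies on exactly one component, and that the degree of a component is the number of the $\xi_i$ that it contains. The resulting partition of the five points is preserved by the Galois group. Thus either $\Ccal$ is an irreducible quintic, or it is a union of five lines, one through each $\xi_i$.

Suppose that the second alternative holds. By the theorem of Fulton and Hansen \cite{FH79}, two irreducible subvarieties of $\PP^n$ whose dimensions have sum greater than $n$ have connected intersection. So $\Ccal$ is connected, and some two of the lines meet. By double transitivity, every two of them meet. They are not coplanar, and so they all pass through one point $\omega$. This point is not in $\PP(W)$, since the lines meet $\PP(W)$ in five different points. The lines therefore span $\PP(U)$, and $\PP(U)$ is contained in the embedded tangent space $T$ to $\Gcal$ at $\omega$.

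Choose complex coordinates in which $a_{12}$ is the only non-zero entry of $\omega$ above the diagonal. Then $T\cong\PP^6$ is given by $a_{34}=a_{35}=a_{45}=0$, and $\Gcal\cap T$ is defined in $T$ by
\[\mathrm{rank}\begin{pmatrix}a_{13}&a_{14}&a_{15}\\a_{23}&a_{24}&a_{25}\end{pmatrix}\le1.\]
This variety has codimension two in $T$, so it meets $\PP(U)$ in a set of dimension at least two. That is impossible, because $\Ccal$ is a curve. We conclude that $\Ccal$ is an irreducible quintic. It spans $\PP(U)$, since it contains the $\xi_i$ and does not lie in $\PP(W)$.

Now let $L\subset\PP(W)$ be the line spanned by $M_1$ and $M_2$. It is defined over $\Q$, so if it contained one of the $\xi_i$ it would contain all five. Hence $L$ is disjoint from $\Ccal$. Projection from $L$ maps $\Ccal$ onto a curve $\Gamma\subset\PP^2$, which is not a line because $\Ccal$ spans $\PP(U)$. The degree of $\Gamma$ divides five. Thus $\Gamma$ is an irreducible plane quintic, birational to $\Ccal$.

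Let $\widetilde\Ccal$ be the normalization of $\Ccal$, let $g$ be its genus, and let $\psi:\widetilde\Ccal\to\PP^2$ be the induced map. Lines $z\subset\PP^2$ correspond to hyperplanes $H_z\subset\PP(U)$ containing $L$, and the points of $\Ccal\cap H_z$ are the images of the points of the divisor $\psi^*z$, which has degree five. If this divisor has a multiple point, then $H_z$ meets $\Gcal$ in fewer than five points. By (P3), $\Delta$ then vanishes at any quadruple spanning $H_z$.

For $P\in\widetilde\Ccal$, let $m_P$ be the multiplicity of the corresponding branch of $\Gamma$. Let $S$ be the set of points $\psi(P)$ for which $m_P\ge2$, and put $s=\#S$. The divisor $\psi^*z$ has a multiple point if $z$ belongs to the dual curve $\Gamma^*$, and also if $z$ passes through a point of $S$. These lines $z$ make up a reduced curve $\Sigma$ in the dual plane, namely the union of $\Gamma^*$ and $s$ lines. We claim that
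\begin{equation}\label{degS}
6\le\deg\Sigma=\deg\Gamma^*+s\le26.
\end{equation}

The upper bound holds because an irreducible plane quintic has class at most $20$ and has at most six singular points. For the lower bound, we apply the Riemann--Hurwitz formula to the projection of $\Gamma$ from a general point. This gives the class formula
\[\deg\Gamma^*=2g+8-\sum_P(m_P-1).\]
Every point of $\Gamma$ has multiplicity at most four, so that $\deg\Gamma^*\ge8-3s$. This proves (\ref{degS}) when $s\le1$. On the other hand, $\Gamma$ is the dual of $\Gamma^*$. The dual of a line is a point, the dual of a conic is a conic, and the dual of an irreducible cubic has degree $3$, $4$ or $6$. Hence $\deg\Gamma^*\ge4$, which proves (\ref{degS}) when $s\ge2$.

Let $z_0$ be the point of the dual plane for which $H_{z_0}=\PP(W)$. Since $\Delta(W)\ne0$, it does not lie on $\Sigma$. As $\Sigma$ is reduced, the discriminant of its restriction to a variable line through $z_0$ is a non-zero binary form, of degree at most $26\cdot25=650$. Thus all but at most $650$ of the lines through $z_0$ meet $\Sigma$ in $\deg\Sigma$ distinct points.

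For each integer $h$ the lattice $N$ in (\ref{Ndef}) is primitive, and the hyperplanes of $\PP(U)$ containing $\PP(N)$ form a line through $z_0$. Different values of $h$ give different lines. For some $h$ with $0\le h\le650$, this line therefore meets $\Sigma$ in at least six points. These are distinct zeros of the form (\ref{phi}), which is not identically zero because $\Delta(W)\ne0$. The pencil is good, as required.

\section{Proof of Lemmas \ref{reduce} and \ref{sublat}}\label{last}

We begin with Lemma \ref{reduce}. Let $K\in\Fcal$. By (P1) there is an $\M\in\La^4$ with $R(\M)\cong\Ocal_K$. The four matrices are linearly independent by (P2), and so they span an admissible lattice $W$. By (P4) we may write $\M=(g_4,g_5)\M_0$, where $\M_0$ is one of three fixed real quadruples, $g_4\in\GL_4(\R)$ and $g_5\in\SL_5(\R)$. Then (P2) gives $|\det g_4|\asymp X^{1/10}=B^4$.

After replacing $\M$ by a translate under $\SL_5(\Z)$, we may suppose that $g_5$ lies in a Siegel set, as in \cite[\S2.1]{Bha10}. This allows us to write $g_5=D\kappa$, where $\kappa$ lies in a fixed compact subset of $\GL_5(\R)$ and $D=\mathrm{diag}(t_1,\ldots,t_5)$, the $t_i$ being non-decreasing powers of two with product $\asymp1$. The norm $\|M\|$ attached to $t$ is the standard Euclidean norm of $D^{-1}MD^{-1}$. With respect to this norm we therefore have $\det W\asymp|\det g_4|\asymp B^4$. Let $\la_1\le\cdots\le\la_4$ be the successive minima of $W$, rounded up to powers of two. Minkowski's second theorem then gives (\ref{shape1}).

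To verify (\ref{shape2}), take a basis $M_1,\ldots,M_4$ of $W$ with $\|M_k\|\ll\la_k$. The $(i,j)$ entry of $M_k$ is an integer of size $O(\la_kt_it_j)$. So if $\la_kt_it_j$ is less than a sufficiently small constant, then the $(i',j')$ entry of $M_{k'}$ vanishes for all $k'\le k$, $i'\le i$ and $j'\le j$ with $i'<j'$. The triples $(k,i,j)$ occurring in (\ref{shape2}) are
\[(1,2,5),\ (1,3,4),\ (2,1,5),\ (2,2,4),\ (3,1,4),\ (3,2,3),\ (4,1,3).\]
Bhargava \cite[Lemma 10]{Bha10} shows that each of the seven resulting patterns of zeros prevents $R(W)$ from being an integral domain. Thus (\ref{shape2}) holds, and $(\la,t)$ is a shape.

Now let $\gamma\in\SL_5(\Z)$ be lower triangular and unipotent, with $|\gamma_{ij}|\le t_i/t_j$ for $i>j$. There are at least $\del(t)$ such matrices. For each of them, $D^{-1}\gamma D$ and its inverse have bounded entries, whence $\|\gamma\cdot M\|\asymp\|M\|$ for all $M$. It follows that $\gamma\cdot W\in\Wcal(\la,t)$. If an element $\gamma'$ of $\SL_5(\Z)$ preserves $W$, then $(g,\gamma')$ stabilizes $\M$ for some $g\in\GL_4(\Z)$. By (P4) there are at most $120$ such elements. The field $K$ therefore accounts for at least $\del(t)/120$ members of $\Wcal(\la,t)$. Since a lattice determines its field, this proves the inequality in Lemma \ref{reduce}.

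For the final assertion of that lemma, we multiply together the seven inequalities (\ref{shape2}), to obtain
\[(\la_1\la_2\la_3)^2\la_4\,(t_1t_2t_3t_4)^3t_5^2\gg1.\]
By (\ref{shape1}) this says that $\la_4t_5\ll B^8$. Since $\la_4\gg B$ and $t_5\gg1$, all the $\la_k$ and $t_i$ are $O(B^8)$. The lower bounds then follow from (\ref{shape1}).

Lastly we prove Lemma \ref{sublat}. Using a reduced basis for $\Gamma$, as in (\ref{orth}), we see that $\Gamma$ has $O(P_\Gamma(r))$ vectors of length $O(r)$. Hence there are $O(\prod_kP_\Gamma(r_k))$ tuples $(e_1,\ldots,e_s)$ of vectors in $\Gamma$ with $\|e_k\|\ll r_k$. Every sublattice to be counted has a basis $e_1,\ldots,e_s$ of this kind. It then has at least $\del(r)$ such bases, namely
\[e_l+\sum_{k<l}c_{lk}e_k\qquad(1\le l\le s),\]
where the $c_{lk}$ are integers with $|c_{lk}|\le r_l/r_k$. Dividing by $\del(r)$ gives the lemma.

\end{document}
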